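# Fundamental groups of real line arrangements: unsolvable word problem and torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an arrangement of lines in $\mathbb{CP}^2$, defined over $\mathbb Q$, whose complement has a fundamental group with unsolvable word problem. In particular, arrangement groups need not be residually finite or linear, and the pure shard monoid of Defant and Williams need not be finitely presented. For every $n\ge2$ we also construct a rational line arrangement whose group has a central element of order $n$. This answers the question of Falk and Randell whether all arrangement groups are torsion-free.

## 1. Introduction

For a line arrangement $\mathcal A$ in $\mathbb P^2=\mathbb{CP}^2$, let $G(\mathcal A)$ be the fundamental group of its complement. A real $\mathcal A$ is the projectivization of a central arrangement $\mathcal H$ in $\mathbb R^3$, and the Salvetti complex of $\mathcal H$ has fundamental group $G(\mathcal A)\times\mathbb Z$.

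Defant and Williams [DW] showed that Salvetti's generators [Sa] are indexed by shards, and studied the *pure shard monoid* that they generate. They observed that the divisors of the full twist need not form a lattice, which prevents the use of Garside theory. We show that no other method can provide computable normal forms for these groups in general.

**Theorem A.** *Let $E\subseteq\mathbb Z_{\ge0}$ be recursively enumerable. There are a line arrangement $\mathcal A$ defined over $\mathbb Q$, a finitely generated free group $F$, a homomorphism $F\to G(\mathcal A)$, an automorphism $\theta$ of $F$, and $w\in F$, such that for all $n\ge0$*
$$\theta^n(w)=1\text{ in }G(\mathcal A)\iff n\in E.$$

**Corollary B.** *There is a rational line arrangement whose group has unsolvable word problem. This group is not residually finite and is not linear over any field. For any base region, the associated pure shard monoid has unsolvable word problem and is not finitely presented.*

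**Theorem C.** *For every $n\ge2$ there is a rational line arrangement $\mathcal A$ such that $G(\mathcal A)$ has a central element of order exactly $n$.*

*Proof of Corollary B.* Take $E$ non-recursive. Finitely presented residually finite groups have solvable word problem, and finitely generated linear groups are residually finite.

Every shard loop $\ell$ occurs in a factorization of the central full twist $\Delta^2$ into shard loops [DW, §4.2]. So $\Delta^2\ell^{-1}$ lies in the monoid, and multiplying by powers of $\Delta^2$ reduces the word problem of the group to that of the monoid. Equal positive words have equal length, so a finite presentation of the monoid would solve its word problem. ∎

Failure of residual finiteness can also be seen directly. Take $E=\{n\ge1\}$. Then $w\neq1$ in $G(\mathcal A)$, but $w$ dies in every finite quotient $Q$, because $\theta$ permutes the finite set $\operatorname{Hom}(F,Q)$.

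### Previous results

The positive results concern special classes.

- Groups of simplicial arrangements are torsion-free and have solvable word problem (Deligne [De]).
- Groups of fiber-type arrangements are iterated semidirect products of free groups [FR1] and are linear [CCP].
- Several further families embed in products of free groups [CFR, CF].

In the other direction, arrangement groups are not determined by the intersection lattice [Ry], and neither are their profinite completions [Su]. They can fail higher finiteness properties (see [ACM]), and their lower central series quotients can have torsion (see [AGV]).

Torsion in the group itself is Problem 2.3 of [FR2]. The question of residual finiteness for plane curve complements goes back to Zariski. Toledo [To] found projective varieties whose groups are not residually finite, but I know of no earlier example among plane curve complements.

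Corollary B contradicts the preprint [Hi], which asserts residual finiteness for all real line arrangements. That argument rests on the claim [Hi, Theorem 1.0.3] that a graph of groups satisfying Hempel's criterion stays residually finite when a section of the fundamental group of the graph is killed. This claim is false. View $\langle a\rangle*\langle t\rangle$ as a loop of groups with trivial edge group, and take the section $t\mapsto t[t,t^a]^{-1}$. The quotient is Baumslag's non-residually finite group [Ba].

### Method

The arrangement in Theorem A has two lines $g,d$ meeting in a double point. Braid monodromy spreads the commutation relation at that point to many pairs of conjugate meridians. We arrange that the monodromy orbit encodes a system of equations in a free group. Section 2 gives the equations, Section 3 builds three auxiliary arrangements, and Section 4 joins them. Section 5 proves Theorem C and is independent of the rest.

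## 2. Equations in paths

Fix $T=\{t_1,t_2,t_3\}\subset\mathbb Q$ and distinct $o_0,o_1,o_2\in\mathbb Q\setminus T$. Put $X_S=\mathbb P^1\setminus S$. A *path class* is a homotopy class rel endpoints, and paths compose from left to right.

A *path system* consists of the following data.

- Finitely many variables, each with an ordered pair of distinct endpoints among the $o_i$.
- Finitely many equations $e$. Each has a set $T_e\subseteq T$ with $|T_e|\ge2$, an ordering $(m_0,m_1,m_2)$ of the $o_i$, and three *slots* $x,y,z$. The slots are occupied by variables with endpoints $(m_0,m_1)$, $(m_1,m_2)$ and $(m_0,m_2)$, respectively.
- A subset of *input equations*. These have $T_e=T$, and their first slots are occupied by distinct variables.

A *labeling* assigns to every slot of every $e$ a path class in $X_{T_e}$ with the given endpoints. An *input* prescribes the first label of each input equation. A labeling is *admissible* if it agrees with the input and $xy=z$ holds in every equation. It is *coherent* if it is induced by one path class in $X_T$ for each variable. The system is *solvable* if some labeling is both admissible and coherent.

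**Lemma 1.** *There are a path system and inputs $\iota_n$ such that the system is solvable for $\iota_n$ exactly when $n\in E$. Only one entry of $\iota_n$ depends on $n$, and it has the form $a^nc$ for a fixed loop $a$ and path $c$. Two of the other entries, which we call distinguished, have the same endpoints but different values.*

*Proof.* The group $\pi_1(X_T,o_0)$ is free on loops $a,b$ around $t_1,t_2$. Filling in $t_2$ or $t_1$ gives the exponent sums $|\cdot|_a$ and $|\cdot|_b$.

By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], $n\in E$ if and only if a fixed finite system of equations of the forms $i+j=k$, $ij=k$, $i=1$, $i=n$ has an integer solution. Represent $i$ by $a^i$, that is, by an unknown commuting with $a$. Addition becomes the group product. For multiplication we use an idea of Büchi and Senger [BS]; see [CG] for groups. We have $ij=k$ if and only if there are $p,q$ with
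$$[p,a^ib]=1,\quad[q,ab]=1,\quad|q|_a=j,\quad|p|_b=|q|_b,\quad|p|_a=k.$$
Indeed $ab$ and $a^ib$ are primitive, so the first four conditions say that $q=(ab)^j$ and $p=(a^ib)^j$.

With extra unknowns, all conditions take the form $pq=p'$, imposed in the free group or in one of the two cyclic quotients. The constants are $1,a,b,a^n$.

Choose paths $c_1,c_2$ from $o_0$ to $o_1,o_2$. For each unknown or constant $p$, introduce variables $p_{01},p_{12},p_{02}$, intended to equal $pc_1$, $c_1^{-1}pc_2$, $pc_2$. Impose
$$p_{01}1_{12}=p_{02},\qquad 1_{01}p_{12}=p_{02}$$
in $X_T$. Translate $pq=p'$ as $p_{01}q_{12}=p'_{02}$ in the appropriate $X_{T_e}$. Finally, prescribe $1_{01},1_{12},a_{01},b_{01},(a^n)_{01}$ by placing each in the first slot of an input equation with two fresh variables. The distinguished entries are $1_{01}$ and $a_{01}$. ∎

## 3. Three gadgets

### 3.1 Construction

Use affine coordinates $(\sigma,\zeta)$ on $\mathbb P^2$. Put
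$$g=\{\sigma=0\},\qquad d=\{\sigma=1\},\qquad L=\{\zeta=0\},$$
and let $r=g\cap d$, a point at infinity. Write $[\xi,\eta]$ for the line $\zeta=(1-\sigma)\xi+\sigma\eta$. For $A,B\in\mathbb C^*$, define
$$\operatorname{Pen}(m;A,m';B,m'')=\frac{m\zeta-Am'(1-\sigma)-Bm''\sigma}{\zeta-A(1-\sigma)-B\sigma}.$$
This function takes the values $m,m',m''$ at $r$, $g\cap L$, $d\cap L$. Its level line at $t$ is
$$\Big[A\frac{t-m'}{t-m},\ B\frac{t-m''}{t-m}\Big].$$

A *register* with scale $A$ and endpoints $m\ne m'$ is the image of a set $T_e$ under $t\mapsto A(t-m')/(t-m)$. This map identifies paths from $m$ to $m'$ in $X_{T_e}$ with paths from $\infty$ to $0$ avoiding the register.

Choose scales $A_e$ for the equations, $B_x$ for the slots, $C_v$ for the variables, and $D_e$ for the input equations. The two distinguished input equations share the same $D_e$. We define three arrangements $\mathcal G_0,\mathcal G_1,\mathcal G_2$, called *gadgets*. Each contains $L$ and the level lines at $t\in T_e$ of the following functions.

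- In $\mathcal G_0$, for each input equation $e$, take $\operatorname{Pen}(m_0;D_e,m_1;A_e,m_1)$.
- In $\mathcal G_1$, for each equation $e$ with slots $x,y,z$, take
$$\begin{aligned}\rho_z&=\operatorname{Pen}(m_0;A_e,m_1;B_z,m_2),\\ \rho_x&=\operatorname{Pen}(m_0;A_e,m_1;B_x,m_1),\\ \rho_y&=\operatorname{Pen}(m_1;A_eB_y/B_z,m_1;B_y,m_2).\end{aligned}$$
- In $\mathcal G_2$, for each slot $x$ of each $e$, occupied by a variable $v$ with endpoints $m,m'$, take $\operatorname{Pen}(m;B_x,m';C_v,m')$.

Call these level lines the *main lines*. The functions in $\mathcal G_0$ and $\mathcal G_2$ are constant on $L$. In $\mathcal G_1$,
$$\rho_x|_L\text{ and }\rho_y|_g\text{ are constant},\qquad\rho_x|_g=\rho_z|_g,\qquad\rho_y|_L=\rho_z|_L.\tag{1}$$

We complete each gadget in two steps.

1. Choose a point $Q$ and add the lines joining $Q$ to all intersection points of two main lines. Let $V_j$ be the complement in $\mathbb P^2$ of these new lines and the main lines.
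2. Choose $O\in d$ and $O'\in g$. Add the lines joining $O$ to the points of $g\setminus V_j$, and those joining $O'$ to the points of $d\setminus V_j$.

The lines $g,d$ are not members of $\mathcal G_j$. Let $\Xi_j,H_j\subset\mathbb C$ be the sets of $\zeta$-coordinates at which the lines of $\mathcal G_j$ meet $g$ and $d$.

Let $I_1$ consist of $0$ and the registers with scale $A_e$ and endpoints $m_0,m_1$, for the input equations $e$. Let $I_2$ consist of $0$ and the registers with scale $B_x$, one for each slot. Then $I_j\subseteq H_{j-1}\cap\Xi_j$ for $j=1,2$.

### 3.2 Parameters

Let $\mathcal P_j$ be the connected manifold of all choices of scales and of $Q,O,O'$ for $\mathcal G_j$. For $j=1,2$ we also let the endpoints move. In $\mathcal P_1$, each equation has its own triple of distinct points of $\mathbb C\setminus T_e$. In $\mathcal P_2$, each variable has its own pair of distinct points of $\mathbb C\setminus T$.

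Call a parameter *good* if:

- the lines of $\mathcal G_j\cup\{g,d\}$ have only the incidences prescribed by the construction;
- no two lines of $\mathcal G_j$ meet at infinity or on $\sigma=-2,-1,2,3$.

Among the main lines, the prescribed incidences are the centers of the pencils and the points where pencils that agree on $g$, $d$ or $L$ meet that line.

*For any fixed endpoints, general values of the other parameters are good.* To see this, first choose the $C_v$ so that their registers on $d$ are disjoint. Then add the pencils one at a time, with $\rho_z$ before $\rho_x,\rho_y$, and with the pencils at $Q,O,O'$ last. The free parameters of each new pencil move its center densely through the plane or through its prescribed line. They move each of its lines densely through all lines, or through all lines containing one prescribed point. So every unwanted incidence can be avoided.

The good parameters therefore form a nonempty Zariski open set $\mathcal P_j^\circ$, on which the incidence pattern is constant.

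Fix good rational parameters, with the original endpoints $o_i$, such that:

- $H_{j-1}\cap\Xi_j=I_j$ for $j=1,2$;
- the registers of each $I_j$ are *separated*, meaning that they lie in disjoint round annuli centered at $0$.

The first condition is generic, since each of the other points of $H_{j-1}$ or $\Xi_j$ moves with a parameter absent from the other of the two gadgets. The second is a nonempty open condition on the scales. We call these the *standard parameters*.

### 3.3 An invariant of unsolvable systems

Projection from $Q$ makes $V_j$ a bundle of punctured planes over a punctured sphere. Hence $V_j$ is aspherical.

**Lemma 2.** *Let $\gamma_g\subset g$ and $\gamma_d\subset d$ be loops based at $r$ that are homotopic in the complement of $\mathcal G_j\setminus\{L\}$. Then they are null-homotopic in $g\cap V_j$ and $d\cap V_j$, respectively.*

*Proof.* Projection from $O$ maps this complement to $g\cap V_j$. It fixes $g$ and sends $d$ to $r$. Projection from $O'$ gives the other assertion. ∎

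Fix an input. A path from $\infty$ to $0$ avoiding $I_j\setminus\{0\}$ determines one path class for each register. Let $\varphi_1$ be the indicator function of the paths whose classes in $I_1$ equal the input. Let $\varphi_2$ be the indicator function of the paths whose classes in $I_2$ form an admissible labeling. Put $\varphi_0=\varphi_3=0$.

**Lemma 3.** *Suppose the system is not solvable for this input. For $j=0,1,2$ there is a homomorphism*
$$\operatorname{lk}_j:\ker\big(\pi_1(V_j\setminus L,r)\to\pi_1(V_j,r)\big)\to\mathbb Z$$
*with the following property. The positive meridian of $L$ reached along a path $c$ has value $\varphi_j(c)$ if $c\subset g$, and value $\varphi_{j+1}(c)$ if $c\subset d$.*

*Proof.* The universal cover of $V_j$ is contractible. So the first homology of the complement of the preimage of $L$ is free on the meridians of the components of that preimage. It thus suffices to define a function $f_j$ on paths from $r$ to $L$ in $V_j$, invariant under homotopies that slide the endpoint along $L$, with the stated values.

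For $j=0,2$, the defining functions $\rho$ are constant on $L$, so the path classes $\rho(c)$ are invariant.

Let $f_0(c)$ indicate whether these classes equal the input. On $d$ this is $\varphi_1$. On $g$ it vanishes, because the two distinguished functions agree there.

Let $f_2(c)$ indicate whether these classes form an admissible labeling. On $g$ this is $\varphi_2$. On $d$ the labeling is coherent, so $f_2$ vanishes.

For $j=1$, equation (1) shows that $\rho_x(c)$ and $\rho_z(c)\rho_y(c)^{-1}$ are invariant. Let $f_1(c)$ indicate whether these two classes agree for every equation and the classes $\rho_x(c)$ agree with the input. On $d$ this is $\varphi_2$. On $g$ the first condition is automatic by (1), so $f_1=\varphi_1$ there. ∎

### 3.4 Bridges

Let $Z\subset\mathbb C$ be finite and contain $0$. A *tether* in $Z$ is an embedded arc that comes from $+i\infty$ along the imaginary axis, ends at $0$, and otherwise avoids $Z$. We take tethers up to compactly supported isotopy fixing $Z$. They can be restricted to subsets containing $0$, and transported along motions of $Z$.

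For large real $N$, consider the lines $\Sigma_s=\{N\sigma+\zeta=Ns\}$, with coordinate $\zeta$. The line $\ell=[\xi,\eta]$ meets $\Sigma_s$ at
$$z_\ell(s)=\frac{(1-s)\xi+s\eta}{1+(\eta-\xi)/N}.\tag{2}$$
Call $s$ *regular* if these points are distinct for $\ell\in\mathcal G_j$.

We choose constants in the following order: $\kappa$ small, $\delta$ small, $R_0$ large, $N$ large. The $\kappa$-discs about the points of $\Xi_j$ are to be disjoint, and likewise for $H_j$. We require
$$|z_\ell(s)-\xi|<\kappa\ \text{ for }|s|\le2\delta,\qquad|z_\ell(s)-\eta|<\kappa\ \text{ for }|s-1|\le2\delta,\tag{3}$$
and the same estimates with $N=\infty$. By avoiding the discs about the nonzero points, a tether in $\Xi_j$ defines a tether in $\Sigma_s$ for regular $s$ with $|s|\le2\delta$. The same holds for $H_j$ near $s=1$. Put
$$Y=\{|s|<R_0\}\setminus\bigcup_{k=-2}^{3}\{|s-k|\le\delta/2\}.$$

A pair of tethers $(\alpha,\alpha')$ in $(\Xi_j,H_j)$ is a *bridge* if $\alpha$ is transported to $\alpha'$ along some path of regular values from $i\delta$ to $1+i\delta$ that lies in $Y$ and is homotopic in $Y$ to the straight segment.

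**Lemma 4.** *Let $p,p_*\in\mathcal P_j^\circ$. Suppose that at $p_*$ every line other than $L$ has $\operatorname{Im}\xi<0$ and $\operatorname{Im}\eta<0$. The constants can be chosen so that, for every path from $p_*$ to $p$ in $\mathcal P_j^\circ$, the transports of the positive imaginary axis in $\Xi_j$ and in $H_j$ form a bridge at $p$.*

*Proof.* At $p_*$, all $z_\ell(s)$ with $\ell\neq L$ lie in the lower half-plane for $s$ near $[0,1]$. So the two imaginary axes form a bridge there.

The group $\pi_1(\mathcal P_j^\circ)$ is finitely generated. It therefore suffices to show that bridges are preserved along finitely many given paths and their reverses. These lie in the interior of a compact set $K\subset\mathcal P_j^\circ$, over which we choose the constants uniformly.

An intersection point $(\sigma,\zeta)$ of two gadget lines gives the non-regular value $\sigma+\zeta/N$. Over $K$, the points on $g\cup d$ give values within $\delta/4$ of $0$ or $1$. By goodness, the other points give values inside $Y$, at distance more than $2\delta$ from $-2,\dots,3$.

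For large $N$, distinct points of the second kind give distinct values, both at $p$ and at $p_*$. This is a Zariski open condition on the parameter, so after a small perturbation it holds along our paths. The non-regular values in $Y$ then move by an isotopy, and we drag the path defining the bridge along with it. By (3), the tethers at its ends change by transport in $\Xi_j$ and $H_j$. ∎

Draw circles about $0$ separating consecutive registers of $I_j$, and one circle enclosing them all. A tether in $I_j$ is *layered* if it can be drawn to cross each circle once. It determines an isotopy class of embedded arcs in $X_{T_e}$ for each register, and every collection of such arcs occurs. Two layered tethers with the same arcs differ by Dehn twists about the circles, since capping off the boundary of an annulus loses only the boundary twists.

**Lemma 5.** *At the standard parameters, the constants can be chosen so that the following hold.*

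*(a) Let $\beta,\beta'$ be layered tethers in $I_1,I_2$. Suppose that, for each equation, the arcs $x,y,z$ of $\beta'$ satisfy $xy=z$ as path classes. Suppose also that, for each input equation, $x$ is the corresponding arc of $\beta$. Then $\mathcal G_1$ has a bridge restricting to $(\beta,\beta')$.*

*(b) Suppose the arcs of a layered tether $\beta'$ in $I_2$ are induced by one embedded arc in $X_T$ for each variable. Then $\mathcal G_2$ has a bridge whose first member restricts to $\beta'$.*

*Proof.* We first find $p_*$ as in Lemma 4. Put all endpoints in a tiny disc and all scales near $-i$. The main lines are then within $\varepsilon$ of $[-i,-i]$, with $\varepsilon$ as small as we like. Let $k$ be the number of their intersection points. Some $\sigma_Q\in\{0,2,\dots,2k\}$ is at distance at least $1$ from the $\sigma$-coordinates of all these points.

Take $Q=(\sigma_Q,-i)$, $O=(1,-i)$ and $O'=(0,-i)$. The lines through $Q$ have slope at most $(4k+3)\varepsilon$ in absolute value. Hence all lines other than $L$ are close to $[-i,-i]$. A small perturbation gives $p_*$. In each register, the imaginary axis corresponds to the short arc between the endpoints.

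Next we find a motion of the endpoints to their standard positions that carries the short arcs to the required arcs. In (b), shrink the arc of each variable and reverse this motion.

In (a), treat each equation separately, and put $X=X_{T_e}$. Move $m_0$ along any path $c$, move $m_1$ along $cx$, and move $m_2$ along $cz$, avoiding collisions. Since $xy=z$, this gives three arcs in the correct path classes.

Two embedded arcs in the same path class differ by an element of
$$K_2=\ker\big(\pi_1\operatorname{Conf}_2(X)\to\pi_1(X^2)\big).$$
Indeed, $\pi_1\operatorname{Conf}_2(X)$ is transitive on embedded arcs. Moreover, each element of $\pi_1(X^2)$ preserving the path class of an arc lifts to one preserving the arc: shrink the arc and move it as a whole.

The group $K_2$ is generated by meridians of the diagonal. Each lifts to a meridian of the corresponding diagonal in $\operatorname{Conf}_3(X)$, which acts trivially on the other two arcs. So we can correct the three arcs one at a time.

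Now move from $p_*$ to the standard parameter in three stages.

1. Multiply the scales by positive reals until the registers are very far apart, in their standard order. Their points stay in the lower half-plane, so the restricted tethers remain the imaginary axis.
2. Perform the motion of the endpoints. If the scales are far enough apart, each register stays in its own annulus. The restricted tethers remain layered and acquire the required arcs.
3. Move the scales to their standard values, keeping the registers separated. The scales of these registers are independent parameters. Rotating all scales inside a given circle by $2\pi$ performs the Dehn twist about that circle. We use this to obtain the required layered tethers exactly.

Move the remaining parameters arbitrarily, perturb the path into $\mathcal P_j^\circ$, and apply Lemma 4. ∎

## 4. Proof of Theorem A

### 4.1 The arrangement

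Choose rational $c_0,c_1,c_2$ such that the numbers $c_j+\eta-\xi$ are distinct as $[\xi,\eta]$ ranges over all lines of all $\mathcal G_j$. For a large integer $N$, put
$$N_j=N+c_j,\qquad h_0=0,\qquad h_{j+1}=h_j+N_j.$$
Use $N_j$ in place of $N$ for $\mathcal G_j$ in §3.4. Take $\kappa$ small enough that the $\kappa$-discs about the points of $H_{j-1}\cup\Xi_j$ are disjoint.

Place the gadgets in one plane, with coordinates $(\sigma,u)$, by the maps
$$(\sigma,\zeta)\longmapsto(\sigma,\ h_j+N_j\sigma+\zeta).$$
These preserve $g$ and $d$. The coordinate $\zeta$ of $\mathcal G_j$ on $g$, and that of $\mathcal G_{j-1}$ on $d$, both become $u-h_j$.

Let $\mathcal A$ consist of $g$, $d$, the three gadgets, and the horizontal lines $u=\text{const}$ through all affine intersection points of these lines. The line at infinity is not included. This arrangement is defined over $\mathbb Q$.

Let $M$ be its complement, and let $M'$ be the complement of $\mathcal A\setminus\{g,d\}$. Let $U$ be $\mathbb P^1$ minus the heights of the horizontal lines. The gadget lines have distinct nonzero slopes, so $u:M'\to U$ is a fiber bundle, also over $\infty$. The lines $g,d$ give two sections, which meet only at $r$, over $\infty$.

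In a fiber of $M$ over a finite height, consider an embedded arc joining the punctures $\sigma=0$ and $\sigma=1$. It determines meridians of $g$ and $d$, up to simultaneous conjugation. Call the arc *commuting* if they commute in $\pi_1(M)$. This property is invariant under transport.

For $\operatorname{Im}u>0$, the segment $J=[0,1]$ meets no gadget line, since these lines are real. As $u\to i\infty$ it shrinks to the double point $r$. So $J$ is commuting.

For $|u|\le(R_0+5)N$, the punctures coming from $\mathcal G_j$ lie in a disc $\mathbb D_j$ of radius $O(1/N)$ centered at
$$s_j=\frac{u-h_j}{N_j}=\frac uN-j+O(1/N).$$
In the coordinate $\zeta=N_j(s_j-\sigma)$, they are the points $z_\ell(s_j)$ of (2).

When $\operatorname{Im}u\ge\delta N/2$, the three discs form a row above $J$. A tether $\alpha$ in $\mathbb D_j$ leaves the disc downward, and we extend it by a straight segment to $J$. The *lasso* $\Lambda(\alpha)$ is the arc obtained by pushing a finger of $J$ along this extended tether and across its terminal puncture.

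Put $u_j=h_j+i\delta N$. By (3), a tether in $\Xi_j$ has a lasso at height $u_j$, and a tether in $H_j$ has one at height $u_{j+1}$.

### 4.2 Moving lassos

**Lemma 6.**

*(a) If $(\alpha,\alpha')$ is a bridge of $\mathcal G_j$, then $\Lambda(\alpha)$ is commuting if and only if $\Lambda(\alpha')$ is.*

*(b) The same holds if $\alpha'$ in $H_{j-1}$ and $\alpha$ in $\Xi_j$ have the same restriction to $I_j$, for $j=1,2$.*

*(c) The lasso of every tether in $H_2$ is commuting.*

*Proof.* (a) Let $s_j$ follow the path defining the bridge, slightly perturbed to avoid the removed heights and to start and end at $u_j,u_{j+1}$. While $s_j\in Y$, the three discs and the points $0,1$ remain disjoint. Their motion therefore depends, up to isotopy, only on the homotopy class of the path in $Y$. This is the class of the straight segment, along which the row of discs slides above $J$. Inside $\mathbb D_j$, the tether $\alpha$ is transported to $\alpha'$. So $\Lambda(\alpha)$ is transported to $\Lambda(\alpha')$.

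(b) Let $\mu(\alpha)$ be the loop that follows $\alpha$, circles $0$ counterclockwise, and returns. At height $u_j$, the disc $\mathbb D_j$ lies above $0$ and $\mathbb D_{j-1}$ lies above $1$. Let $P_g$ push the puncture $0$ along $\mu(\alpha)$ in $\mathbb D_j$. Let $P_d$ push the puncture $1$ along $\mu(\alpha')$ in $\mathbb D_{j-1}$. These maps have disjoint supports.

A lasso is obtained by pushing the left end of $J$ counterclockwise around the terminal puncture, or the right end clockwise. Thus
$$\Lambda(\alpha)=P_gJ,\qquad\Lambda(\alpha')=P_d^{-1}J.$$

Since $\Xi_j\cap H_{j-1}=I_j$, the group $\pi_1(\mathbb C\setminus(\Xi_j\cup H_{j-1}))$ surjects onto the fiber product of $\pi_1(\mathbb C\setminus\Xi_j)$ and $\pi_1(\mathbb C\setminus H_{j-1})$ over $\pi_1(\mathbb C\setminus I_j)$. Indeed, in compatible free bases, words $p,q$ with common image $c$ lift to $pc^{-1}q$. So some loop $\mu$ maps to both $\mu(\alpha)$ and $\mu(\alpha')$. Represent it in $|\zeta|\le\delta N$, based at $i\delta N$, and avoiding the $\kappa$-discs.

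Let $u-h_j$ traverse $\mu$. Then $g$ traverses $\mu$ in the coordinate $\zeta$ of $\mathcal G_j$, and $d$ traverses $\mu$ in that of $\mathcal G_{j-1}$. By (3), the punctures of these two gadgets stay in their $\kappa$-discs. The third gadget stays far from $J$. So the monodromy is $P_gP_d$, up to homeomorphisms supported in discs that our arcs avoid. It sends $P_d^{-1}J$ to $P_gJ$.

(c) Apply the same argument at $u_3$. There is no gadget near $g$, so the monodromy sends $P_d^{-1}J$ to $J$. ∎

### 4.3 The words

Choose a layered tether $\beta_0$ in $I_1$ whose arcs represent $\iota_0$. Consider the register whose input is $a^nc$. Pushing its initial endpoint along $a^{-1}$ multiplies its path class by $a$ on the left. This push lifts to a homeomorphism supported in the annulus of that register. Its powers carry $\beta_0$ to layered tethers $\beta_n$ whose arcs represent $\iota_n$.

Lift this mapping class further to a homeomorphism $\theta$ supported in $\mathbb D_0$ and fixing the $\kappa$-discs about $H_0$. Lift $\beta_0$ to a tether $\tau_0$ in $H_0$, and put $\tau_n=\theta^n\tau_0$. Then $\tau_n$ restricts to $\beta_n$, and $\Lambda(\tau_n)=\theta^n\Lambda(\tau_0)$.

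Let $F$ be the fundamental group of the fiber of $M$ over $u_1$. Let $w\in F$ be the commutator of the two meridians determined by $\Lambda(\tau_0)$. Theorem A now amounts to the statement that $\Lambda(\tau_n)$ is commuting if and only if the system is solvable for $\iota_n$.

### 4.4 A solution gives a relation

Given a solution, represent each variable by an embedded arc. For the input variables, use the arcs of $\beta_n$. Choose a layered tether $\beta'$ in $I_2$ with these arcs.

Lemma 5 gives a bridge $(\alpha_1,\alpha_1')$ of $\mathcal G_1$ restricting to $(\beta_n,\beta')$. It also gives a bridge $(\alpha_2,\alpha_2')$ of $\mathcal G_2$ with $\alpha_2$ restricting to $\beta'$. By Lemma 6(a) and (b), the lassos of
$$\tau_n,\quad\alpha_1,\quad\alpha_1',\quad\alpha_2,\quad\alpha_2'$$
are either all commuting or all non-commuting. The last is commuting by Lemma 6(c).

### 4.5 A relation gives a solution

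Suppose $\Lambda(\tau_n)$ is commuting. Lift it to the universal cover $\widetilde{M'}$, which is a bundle of open discs over the contractible surface $\widetilde U$. Its endpoints lie on lifts $\tilde g,\tilde d$, which are sections of this bundle.

These sections must meet. Otherwise their complement is a bundle of twice-punctured discs over $\widetilde U$. Its fundamental group is then free on the two meridians determined by the lifted arc. But a null-homotopy of their commutator in $M$ would lift to this complement.

The sections can meet only over $r$. So in $M'$ the lasso is homotopic to a path in $g$ ending at $r$, followed by a path in $d$. It is also homotopic to $J$ followed by $\mu(\tau_n)^{-1}$. Sliding $J$ up to $r$ gives
$$\gamma_d=\lambda\gamma_g\quad\text{in }\pi_1(M',r).\tag{4}$$
Here $\gamma_g$ and $\gamma_d$ are loops in $g$ and $d$, and $\lambda$ is the meridian of the line $L$ of $\mathcal G_0$ determined by $\tau_n$.

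In the complement of $\mathcal G_0$, the loop $\lambda$ is homotopic to the loop $\mu(\tau_n)$ on $d$. To see this, keep $\zeta$ fixed and move $\sigma$ linearly to $1$. By (3) with $N=\infty$, no line is crossed.

Projecting (4) to $U$ shows that $\gamma_g$ and $\gamma_d$ are the lifts of a single class $\gamma\in\pi_1(U,\infty)$. The loop $\lambda$ is trivial in the complement of each $\mathcal G_j\setminus\{L\}$. By Lemma 2, $\gamma_g$ and $\gamma_d$ are therefore products of meridians of $L$ and their inverses, within $g\cap V_j$ and $d\cap V_j$.

Suppose the system is not solvable, and apply Lemma 3. Since $\varphi_0=\varphi_3=0$,
$$\operatorname{lk}_0(\gamma_g)=0=\operatorname{lk}_2(\gamma_d).$$
For $j=1,2$ we also have
$$\operatorname{lk}_{j-1}(\gamma_d)=\operatorname{lk}_j(\gamma_g).$$
Indeed, both sides are computed in the same way. Lift $\gamma-h_j$ to the universal cover of $\mathbb P^1\setminus(I_j\setminus\{0\})$, and add its winding numbers about the lifts of $0$, weighted by $\varphi_j$.

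Finally, $\lambda$ is trivial in the complements of $\mathcal G_1$ and $\mathcal G_2$, while $\operatorname{lk}_0(\lambda)=\varphi_1(\beta_n)=1$. So (4) gives
$$1=\operatorname{lk}_0(\gamma_d)=\operatorname{lk}_1(\gamma_g)=\operatorname{lk}_1(\gamma_d)=\operatorname{lk}_2(\gamma_g)=\operatorname{lk}_2(\gamma_d)=0.$$
This contradiction proves Theorem A. ∎

## 5. Proof of Theorem C

Notation is reset in this section. We use $[a,b]=a^{-1}b^{-1}ab$ and write $\gamma_k$ for the lower central series.

### 5.1 The arrangement

Take a large square grid on a torus. Call its vertices *rows* and its faces *columns*. An oriented edge $R$ determines a *rectangle*, consisting of its two endpoints and its two adjacent faces. Put
$$\varepsilon_R=\text{head}-\text{tail},\qquad\varepsilon'_R=\text{left}-\text{right},$$
viewed as functions on rows and on columns. The product $\varepsilon_R\otimes\varepsilon_R'$ gives signs to the four corners of the rectangle. Each corner belongs to exactly two rectangles, with opposite signs.

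Delete $n$ edges that are far apart. Identify all their heads, all their tails, all their left faces, and all their right faces. The remaining rectangles have these properties.

- **(R1)** Two rectangles share at most one row and at most one column. No row or column belongs to all rectangles.
- **(R2)** Four corners each belong to exactly $n$ rectangles, all with the same sign. Every other corner is *ordinary*: it belongs to two rectangles, with opposite signs.
- **(R3)** Any two rectangles are connected by a chain through ordinary corners.

Realize the rows as horizontal lines with $y<0$, and the columns as vertical lines with $x<0$. For each rectangle $R$, add a general line $H_R$ with positive intercepts on both axes. Through the two points where $H_R$ meets the rows of $R$, add vertical lines. Through the two points where it meets the columns of $R$, add horizontal lines. Call these four lines *auxiliary*. All choices can be rational.

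Let $\mathcal A$ be the resulting arrangement. Its affine intersection points are double points, except for four triple points on each $H_R$. The lines $H_R$ have distinct slopes. Let $G^+$ be the group of the affine complement. Then $G(\mathcal A)$ is the quotient of $G^+$ by a meridian of the line at infinity.

Let $\mathcal A_R$ consist of $H_R$ and the eight other lines through its triple points. Its affine complement is the configuration space of two points in a four-punctured plane. Write $\Gamma_R$ for its group and $\pi_R:G^+\to\Gamma_R$ for the natural map.

The coordinates give a map $G^+\to F\times F'$, where $F$ and $F'$ are free on meridians of the horizontal and vertical lines. Let $N$ be its kernel, and let $N_R$ be the normal closure of a meridian of $H_R$.

**Lemma 7.** *The map $\pi_R$ is injective on $N_R$. Consequently $N=\prod_RN_R$ is a direct product, and $\ker\pi_R$ centralizes $N_R$.*

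*Proof.* Use Salvetti's presentation, based at the region containing the origin. By [DW, Theorem 1.1], applied to the cone, there is one generator for each shard. At every triple point, the auxiliary line is the one that does not bound the sector containing the origin. So each auxiliary line has two shards, and each other line has one.

The defining relations are local. At a double point, the loops of the two shards through it commute. At a triple point on $H_R$, let $h$ be the loop of $H_R$. The two auxiliary loops are conjugate by $h^{\pm1}$, and a product of one loop from each of the three lines is central in the local group.

The relations of $\Gamma_R$ are thus among those of $G^+$. This gives a section of $\pi_R$, by which we regard $\Gamma_R$ as a subgroup of $G^+$.

Put $N^0=\Gamma_R\cap N$. Let $\Phi\subset\Gamma_R$ be the fiber group of the projection to $y$. It is free on $h$ and on the loops of the four vertical shards crossing $y=0$. The group $N^0$ is the normal closure of $h$ in $\Phi$.

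We show that every generator belonging to a line outside $\mathcal A_R$ centralizes $N^0$. This gives $N_R=N^0$. By symmetry, it suffices to treat horizontal lines and the lines $H_{R'}$.

A row outside $R$ commutes with $h$, and with one, hence every, loop of each vertical line of $\mathcal A_R$. So it centralizes $\Phi$.

Now take $R'\ne R$, and let $h'$ be the loop of $H_{R'}$. We have $[h,h']=1$. Conjugate the double point relations by $h$ and $h'$. This shows that $h'$ and all loops of the two auxiliary horizontals of $R'$ commute with all generators of $\Phi$, except possibly the loop $c$ of a shared column. By (R1) there is at most one such column. If there is none, we are done.

Otherwise, let $K$ be generated by $h'$ and the loops of the auxiliary horizontal of $R'$ at its triple point on that column. The central element at this triple point is $z=ck$ with $k\in K$. Replace the generator $c$ of $\Phi$ by $z$, obtaining a group $\Phi'$ that commutes with $K$. Then $c$ and $z$ act identically on $\Phi'$. Hence $N^0\subseteq\Phi'$, and $K$ centralizes $N^0$.

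One loop of the other auxiliary horizontal commutes with $c$, and so centralizes $\Phi$. Its second loop is a conjugate by $h'^{\pm1}$, and so also centralizes $N^0$.

This proves injectivity. The consequences follow because $\pi_R$ kills $N_{R'}$ for $R'\neq R$, and normal subgroups with trivial intersection commute. ∎

### 5.2 A central element with $t^n=1$

For $\rho_2\gg\rho_1\gg1$, the set $\{|x|\le\rho_1,\ |y|=\rho_2\}$ meets only vertical lines. Its complement of those lines is a punctured disc times a circle. It gives a lift of $F'$ to $G^+$, with boundary loop $v_0$, and a loop $u_0$ commuting with this lift. The element $q=u_0v_0$ is an inverse meridian of the line at infinity. So
$$G(\mathcal A)=G^+/\langle\!\langle q\rangle\!\rangle.$$

Let $U,V\subset G^+$ be the preimages of $F\times1$ and $1\times F'$. For $u\in U$ and $v\in V$, we have $[[q,v],u]\in N$. Let $\tau_R(u,v)\in G(\mathcal A)$ be the image of its $N_R$-component. It depends only on $\pi_R(u)$ and $\pi_R(v)$, and
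$$\prod_R\tau_R(u,v)=1.\tag{5}$$

If $u$ or $v$ lies in $N$, then $\tau_R(u,v)=1$. Indeed, the component is obtained by replacing that element by its own $N_R$-component, so it lies in $\langle\!\langle q\rangle\!\rangle$.

Now use $[a,bc]=[a,c][a,b]^c$, $[ab,c]=[a,c]^b[b,c]$ and $[U,V]\subseteq N$. They show that $\tau_R(uu',v)$ is a product of a conjugate of $\tau_R(u,v)$ and a conjugate of $\tau_R(u',v)$. The same holds in the second variable. Moreover,
$$\tau_R(u,v_0)=\tau_R(u_0,v)=1.\tag{6}$$
The first equality holds because $[q,v_0]=1$. For the second, we may take $v$ in the chosen lift of $F'$, and then $u_0$ commutes with both $q$ and $v$.

Choose meridians $u_i$ of the horizontal lines whose product is $u_0$ modulo $N$. Choose meridians $v_j$ of the vertical lines similarly. Then $\tau_R(u_i,v_j)=1$ unless both lines belong to $\mathcal A_R$. If one of them is auxiliary for $R$, all other factors in (5) are trivial, so again $\tau_R(u_i,v_j)=1$.

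Only the four corners of $R$ remain. By (6), their values are conjugate to $t_R^{\varepsilon_R(i)\varepsilon'_R(j)}$ for a single element $t_R$.

At an ordinary corner, (5) says that the two elements $t_R$ are conjugate. By (R3), all $t_R$ are conjugate to one element $t$. So $t$ lies in the image of every $N_R$. Every line is absent from some $\mathcal A_R$, and Lemma 7 then shows that $t$ is central. At a non-ordinary corner, (5) now gives $t^n=1$.

### 5.3 The order is exactly $n$

We construct a homomorphism $\gamma_3G^+\to\mathbb Z$. Fix $R$. Number the triple points of $H_R$ by $i=1,\dots,4$. Let $u_i,v_i,h$ now denote the degree-one classes in $\operatorname{gr}\Gamma_R$ of the horizontal line, the vertical line and $H_R$ through the $i$th point.

By Falk and Randell [FR1], $\operatorname{gr}\Gamma_R$ is the semidirect product of free Lie rings
$$\mathbb L(u_1,\dots,u_4,h)\rtimes\mathbb L(v_1,\dots,v_4).$$
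Here $[u_i,v_j]=0$ for $i\ne j$, and $u_i+v_i+h$ commutes with each of its summands. The class of $q$ is $\sum u_i+\sum v_i+h$. Hence
$$[q,h]=0,\qquad[q,u_j]=\sum_i[u_i,u_j],\qquad[q,v_j]=\sum_i[v_i,v_j].$$

Let $\varepsilon_i$ be the value of $\varepsilon_R$ on the $i$th horizontal line, and $\varepsilon_i'$ the value of $\varepsilon_R'$ on the $i$th vertical line. Both are taken to be zero on auxiliary lines, so $\sum\varepsilon_i=\sum\varepsilon_i'=0$.

Define $f_R:\operatorname{gr}_3\Gamma_R\to\mathbb Z$ to be zero on the second factor. On the first, expand in the tensor algebra, send $u_iu_jh$ to $\varepsilon_i\varepsilon'_j$, and send all other monomials to $0$. Then
$$f_R([u_i,[u_j,h]])=\varepsilon_i\varepsilon_j'.$$

The functional $f_R$ vanishes on $[[q,u_i],u_j]$ and $[[q,v_i],v_j]$. Since the two sums above are zero, it also vanishes on
$$[q,[u_j,h]]=[[q,u_j],h]=-[[q,v_j],h].$$
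For $i\ne j$, the Jacobi identity gives
$$[[q,v_j],u_i]=[[v_i,u_i],v_j]=[[u_i,h],v_j]=[u_i,[u_j,h]].$$
Using $\sum_j[q,v_j]=0$ for the case $i=j$, we obtain for all $i,j$
$$f_R([[q,v_j],u_i])=\varepsilon_i\varepsilon'_j.$$
The value on $[[q,u_i],v_j]$ is the same, because the difference is $[q,[u_i,v_j]]$, on which $f_R$ vanishes.

Put $f=\sum_Rf_R\circ\pi_R:\gamma_3G^+\to\mathbb Z$. Let $D$ be generated by $\gamma_4G^+$ and all $[[q,a],b]$ with $a,b\in G^+$. By the calculation and (R2),
$$f(D)\subseteq n\mathbb Z.$$
The component defining $t_R$ is an element $\tilde t\in N_R\cap\gamma_3G^+$ with $f(\tilde t)=\pm1$. It therefore remains to show that
$$\langle\!\langle q\rangle\!\rangle\cap\gamma_3G^+\subseteq D.$$

Modulo $D$, the map $a\mapsto[q,a]$ is a homomorphism with central image. So it factors through $H_1(G^+)$, and every element of $\langle\!\langle q\rangle\!\rangle$ is congruent to some $q^k[q,a]$.

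Suppose such an element lies in $\gamma_3G^+$. Then $k=0$, and $[q,a]$ vanishes in $\operatorname{gr}_2G^+$. Project to the free groups $F$ and $F'$. It follows that the homology class of $a$ is an integer combination of those of $u_0$, $v_0$ and the meridians of the $H_R$.

Each of these classes has a representative commuting with $q$. For $u_0$ and $v_0$ this holds by construction. For $H_R$, use its double point on the line at infinity. Hence $[q,a]\in D$.

Thus $t^k=1$ forces $n\mid k$, and Theorem C is proved. ∎
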